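\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\def\e{\varepsilon}
\def\l{\lambda}
\def\d{\delta}
\def\p{\partial}
\def\iu{\mathrm{i}}
\def\Op{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\fV{\mathfrak{V}}
\def\fM{\mathfrak{M}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title{Failure of the Bethe--Sommerfeld conjecture\\ for two-phase photonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\small\noindent{\bf Abstract.} We study periodic Maxwell and acoustic operators in dimensions two and higher. The analogue of the Bethe--Sommerfeld conjecture asserts that their spectra have finitely many gaps. Our first group of results disproves this for media made of two isotropic non-magnetic materials. For the acoustic operator in every dimension and for the two-dimensional Maxwell operator, the spectrum can even have finite measure, however low the contrast is. For the three-dimensional Maxwell operator, infinitely many complete gaps occur at every sufficiently high contrast. In all three cases a generic two-phase medium has infinitely many gaps. The second group concerns the acoustic operator with a separable H\"older coefficient: the conjecture is true for exponents above $1/2$ and false for exponents below $1/2$. The low-contrast crystals are built by prescribing local mean values on cells of varying size, so that each frequency sees a mirror tuned to it.
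\end{quote}

\section{Introduction}

A periodic Schr\"odinger operator on the line typically has infinitely many spectral gaps. Bethe and Sommerfeld conjectured that in higher dimensions the number of gaps is always finite. After many partial results, among them \cite{DT}, \cite{Sk}, \cite{HM}, this was proved for smooth potentials in every dimension by Parnovski \cite{Pa}. It was extended to smooth perturbations of any order lower than that of the operator in \cite{PS}.

In the theory of photonic crystals the periodic coefficient is the permittivity. It enters the principal part or multiplies the spectral parameter, and it usually takes just two values; see the surveys \cite{Ku1}, \cite{Ku2}. Here the above results do not apply. Any given finite number of gaps can be opened for various scalar operators by making the contrast large or the geometry nearly degenerate \cite{FK}, \cite{HL}, \cite{Po}, \cite{Kh}, and periodic Maxwell operators with gaps were constructed in \cite{Fi2}. Whether one fixed crystal can have infinitely many gaps is the Bethe--Sommerfeld problem for the Maxwell operator. The only finiteness theorem known to us is due to Vorobets \cite{Vo}. It treats two-dimensional crystals with a smooth separable permittivity $\e_1(x_1)+\e_2(x_2)$, and it also shows that such a crystal has no gaps at all if it is nearly homogeneous. We know of no earlier counterexample.

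Our starting point is an idea from non-periodic homogenization. Borisov \cite{Bo} regards a bounded lower order coefficient as a multiplier from $W_2^1$ into its dual. He shows that this multiplier is small exactly when its mean values over small cells are small, and that it then perturbs the resolvent regularly. We apply this with cells that shrink towards the faces of the periodicity cell. At a given frequency, the finest part of a two-phase medium can then be replaced by a graded one, and we are free to design the latter as an almost perfect mirror for this frequency.

In this way we obtain two-phase crystals of arbitrarily low contrast with spectrum of finite measure. We also treat the full three-dimensional Maxwell operator at high contrast, and we find the critical H\"older exponent for the separable problem of \cite{Vo}.

Section~\ref{s2} contains the setting, the theorems and comments on them. In Section~\ref{s3} we work out the examples of media from which our crystals are assembled. Two-phase crystals are treated in Section~\ref{s4}, and continuous coefficients in Section~\ref{s5}.

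\section{Problem and main results}\label{s2}

\subsection{Problem}

Let $d\geqslant2$ and $\square:=(0,1)^d$. Periodicity always refers to the lattice $\Z^d$. We denote by $\Sigma$ the union of the hyperplanes $\{x_i=z\}$, $z\in\Z$, $i=1,\ldots,d$, and put
\[
\Pi(\d):=\{x:\ \dist(x,\Sigma)\leqslant\d\}.
\]
A \emph{medium} is a pair $(A,m)$ of a real symmetric matrix function and a scalar function, both periodic and measurable, such that $\kappa^{-1}I\leqslant A\leqslant\kappa I$ and $\kappa^{-1}\leqslant m\leqslant\kappa$ for some $\kappa$. It generates the self-adjoint operator
\[
\Op(A,m):=-m^{-1}\Div A\nabla\quad\text{in}\quad L_2(\R^d,m\,dx).
\]
We call $\Op(I,m)$ the acoustic operator. For a periodic permittivity $\kappa^{-1}\leqslant\e\leqslant\kappa$, the non-magnetic Maxwell operator is
\[
\cM(\e):=\curl\e^{-1}\curl\quad\text{if }d=3,\qquad
\cM(\e):=\Op(I,\e)\oplus\Op(\e^{-1}I,1)\quad\text{if }d=2.
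\]
The first operator acts in $L_2(\R^3;\mathbb{C}^3)$. The second describes both polarizations of the waves propagating in the plane of periodicity. All operators are defined by their quadratic forms.

A \emph{gap} is a bounded component of the complement of the spectrum in $\R$. For $\cM(\e)$ these are the complete photonic band gaps. Given $0<a<b$, a periodic measurable function is \emph{two-phase} if it takes only the values $a$ and $b$. We ask whether the number of gaps must be finite.

\subsection{Operators, bands and multipliers}

Norms without a subscript are taken in $L_2(\square)$. For $k\in(0,2\pi)^d$, a function is $k$-quasiperiodic if $u(x+z)=e^{\iu k\cdot z}u(x)$ for $z\in\Z^d$. Let $\fV_k$ be the space of such functions in $W^1_{2,loc}(\R^d)$. The band functions $\l_1(k)\leqslant\l_2(k)\leqslant\ldots$ of $\Op(A,m)$ are the min--max values of
\[
\int_\square A\nabla u\cdot\nabla\overline u\,dx\Big/\int_\square m|u|^2\,dx,\qquad u\in\fV_k.
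\]
For the three-dimensional operator $\cM(\e)$ they are the min--max values of $\|\e^{-1/2}\curl H\|^2/\|H\|^2$ on divergence-free $k$-quasiperiodic fields. For such fields $\|\curl H\|=\|\nabla H\|$. The remaining spectrum of the fibre is the eigenvalue $0$ carried by gradients.

The band $I_n$ is the closure of the range of $\l_n$, and the spectrum is the union of the bands \cite{Ku1}. Comparison with constant coefficients gives
\begin{equation}\label{weyl}
\l_n(k)\leqslant Cn^{2/d}\quad(n\geqslant1),\qquad \l_n(k)\geqslant C^{-1}n^{2/d}\quad(n\geqslant3),
\end{equation}
with $C=C(d,\kappa)$. It also shows that $\l_1(k)>0$ locally uniformly in $k$.

Let $\Theta=\Theta(x_1)$ be smooth and $\Theta(x_1+1)=\Theta(x_1)+1$. Multiplication by $e^{\iu t\Theta}$ turns $k$-quasiperiodic functions into $(k+te_1)$-quasiperiodic ones, and so the fibres form an analytic family in $t$ \cite[Ch.~VII, Sect.~4]{Ka}. Hence $\l_n$ is continuous, and each of its one-sided derivatives in $k_1$ satisfies
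\begin{equation}\label{der}
\p_{k_1}\l_n=2\IM\int_\square\Theta'\,\overline u\,(A\nabla u)_1\,dx,\qquad\text{respectively}\qquad
|\p_{k_1}\l_n|\leqslant2\int_\square|\Theta'|\,\e^{-1}|H||\curl H|\,dx,
\end{equation}
for some normalized eigenfunction $u$ or $H$ of the eigenvalue $\l_n(k)$. The other directions are alike. The choice $\Theta=x_1$ shows that $\l_n$ has a Lipschitz constant depending only on $n$, $d$, $\kappa$.

We call the spectrum \emph{thin} if $|I_n|\leqslant C\exp(-cn^\sigma)$ for all $n$, with some $C,c,\sigma>0$. For a direct sum we require this of both summands. A thin spectrum has finite measure. Being unbounded, it has infinitely many gaps.

Following \cite{Bo}, we measure a bounded function $V$ by its multiplier norm
\[
\|V\|_{\fM}:=\sup_{u,v\ne0}\frac{\big|\int_\square Vu\overline v\,dx\big|}{\|u\|_{W_2^1(\square)}\|v\|_{W_2^1(\square)}}.
\]

\subsection{Main results}

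The first group of results concerns two-phase media. We begin with the acoustic operator.

\begin{theorem}\label{t1}
Let $d\geqslant2$, $0<a<b$, $\d>0$, and let $m^0$ be a two-phase function. There is a two-phase function $m$, equal to $m^0$ outside $\Pi(\d)$, such that the spectrum of $\Op(I,m)$ is thin. If $m^0\equiv a$, the set $\{m=b\}$ can be taken to be a union of disjoint closed balls accumulating only at $\Sigma$.
\end{theorem}

In the plane both polarizations can be blocked at once.

\begin{theorem}\label{t2}
Let $d=2$, $0<a<b$, $\d>0$, and let $\e^0$ be a two-phase function. There is a two-phase function $\e$, equal to $\e^0$ outside $\Pi(\d)$, such that the spectrum of $\cM(\e)$ is thin.
\end{theorem}

In space we need a sufficiently high contrast.

\begin{theorem}\label{t3}
There is an absolute constant $b_0$ with the following property. Let $d=3$, $b/a\geqslant b_0$, $\d>0$, and let $\e^0$ be a two-phase function. There is a two-phase function $\e$, equal to $\e^0$ outside $\Pi(\d)$, such that $\cM(\e)$ has infinitely many gaps.
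\end{theorem}

Such media are not exceptional in the sense of category.

\begin{theorem}\label{t4}
In each of the settings of Theorems~\ref{t1}--\ref{t3}, the two-phase functions producing infinitely many gaps form a dense $G_\d$ set in the complete metric space of all two-phase functions with the $L_1(\square)$ distance.
\end{theorem}

The second group concerns continuous coefficients. A function $m$ is \emph{separable} if $m(x)=m_1(x_1)+\ldots+m_d(x_d)$.

\begin{theorem}\label{t5}
Let $d\geqslant2$, $0<\alpha<\frac12$ and $\d>0$. There are a separable periodic function $m$ and a symmetric periodic matrix function $A$ with
\[
\|m-1\|_{C^\alpha}+\|A-I\|_{C^\alpha}<\d
\]
such that the spectra of $\Op(I,m)$ and $\Op(A,1)$ are thin.
\end{theorem}

For separable coefficients the exponent $\frac12$ cannot be raised.

\begin{theorem}\label{t6}
Let $d\geqslant2$, and let $m>0$ be a separable periodic function of class $C^\alpha$ with $\alpha>\frac12$. Then the spectrum of $\Op(I,m)$ contains a half-line. In particular, for $d=2$ the operator $\cM(m)$ has finitely many gaps.
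\end{theorem}

\subsection{Discussion}

Theorems~\ref{t2} and~\ref{t3} give a negative answer to the Bethe--Sommerfeld problem for two-phase dielectric crystals in both physical dimensions. In contrast with the constructions cited in the Introduction, the two materials and the period are fixed once and for all. Theorem~\ref{t2} also shows that in the plane there is no threshold contrast below which complete gaps are impossible. Theorem~\ref{t6} extends the finiteness theorem of \cite{Vo} to all dimensions and all H\"older exponents above $\frac12$. By Theorem~\ref{t5}, it fails for the acoustic operator below $\frac12$, even for nearly homogeneous media.

The role of \cite{Bo} is as follows. To make the bands thin at low contrast, we need mirrors in all coordinate directions, and these mirrors must cross. They keep working at the crossings if the coefficient is separable there. A separable function that depends on two variables takes at least three values, so a two-phase medium cannot have this form. But it can have the same local mean values, and estimate (\ref{mean}) below says that this is enough. That estimate and its proof are taken from the sufficiency part of the local mean value criterion in \cite{Bo}; we only allow the cells to have different sizes.

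Several other ideas are borrowed.
\begin{itemize}
\item Concatenating periodic blocks so that every energy lies in a gap of one of them is the principle of the chirped mirror in optics. It was used to obtain thin spectra of limit-periodic Schr\"odinger operators by Avila \cite{Av} and in \cite{DFL}, and for separable operators in higher dimensions in \cite{DFG}. There the period grows, while ours is fixed.
\item H\"older coefficients with faster and faster oscillations produce other anomalies in \cite{CZ} and \cite{Fi1}.
\item For the second polarization we use a volume-correcting change of variables in the spirit of \cite{DM}, and the $G$-closure theorem of Murat--Tartar and Lurie--Cherkaev \cite{Ta}, \cite{LC}.
\item A gap for the scaffold of Subsection~\ref{ss:sc} was found numerically in \cite{SH}. We prove its existence for thin rods of high permittivity.
\item The proof of Theorem~\ref{t6} is related to the WKB analysis of Christ and Kiselev \cite{CK}.
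\end{itemize}

The following cases are not decided here: smooth non-separable coefficients, two-phase crystals with finitely many smooth inclusions per cell, the endpoint $\alpha=\frac12$, and the three-dimensional Maxwell operator at low contrast.

\section{Examples}\label{s3}

\subsection{Broadband mirror}

Given $h\in(0,1]$ and $D\geqslant1$, we construct a Lipschitz function $q=q_{h,D}$ on $\R$ that vanishes outside $[0,L]$ and obeys
\begin{equation}\label{m1}
|q|\leqslant h,\qquad|q'|\leqslant Ch,\qquad1\leqslant L\leqslant CDh^{-2}.
\end{equation}
It will have the following property: for all $\tau\in[1,4]$ and $\mu\leqslant8$, every solution of
\begin{equation}\label{m2}
-u''-\tau qu=\mu u\quad\text{on }(0,L)
\end{equation}
satisfies
\begin{equation}\label{m3}
|\IM\overline uu'|\leqslant Ce^{-D}\|u\|^2_{L_2(0,L)}.
\end{equation}
The constants are absolute. The flux $\IM\overline uu'$ is constant because the equation is real.

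The function $q$ consists of adjacent blocks and vanishes at the ends of each of them. In the first block, $q=-h$ on an interval of length $2Dh^{-1/2}$, with a linear ramp of unit length on each side. For the other blocks we fix a small absolute constant $c_0>0$ and put
\[
h_1:=c_0h,\qquad p_j:=\Big(\frac h2+\frac{jh_1}4\Big)^{1/2}\leqslant3,\qquad0\leqslant j\leqslant\lceil32/h_1\rceil.
\]
The block with the number $j$ consists of $\lceil4Dp_j^2/h_1\rceil$ periods of the function $-h_1\sin2p_jy$, where $y$ is measured from its left end. There are $O(h^{-1})$ blocks, each of length $O(Dh^{-1})$. This gives (\ref{m1}).

We claim that on some subinterval the transfer matrix $T\in SL_2(\R)$ of (\ref{m2}), acting on $(u,u')$, satisfies
\begin{equation}\label{m4}
\|T\|\geqslant c(1+|\mu|)^2e^D.
\end{equation}
If $\mu\leqslant h/2$, we take the flat part of the first block. The spectral radius of $T$ is then
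\[
\exp\big(2Dh^{-1/2}(\tau h-\mu)^{1/2}\big).
\]
This is at least $e^D$, and at least $\exp(D+|\mu|^{1/2})$ when $\mu\leqslant-1$.

If $h/2\leqslant\mu\leqslant8$, we choose $p=p_j$ such that $\Delta:=\mu-p^2$ obeys $|\Delta|\leqslant h_1/4$. Let $V:=\tau h_1$ and $\beta:=V/p^2\leqslant8c_0$. On the corresponding block,
\[
u''+p^2u=Wu,\qquad W:=V\sin2py-\Delta.
\]
We write $u=z_1\cos py+z_2\sin py$ and $u'=p(-z_1\sin py+z_2\cos py)$. Then
\[
z'=\frac Wp\begin{pmatrix}-\sin py\cos py&-\sin^2py\\ \cos^2py&\sin py\cos py\end{pmatrix}z.
\]
Over one period $\pi/p$ the vector $z$ is multiplied by a matrix $M$ with $\det M=1$ and
\[
M=I+\frac\pi{p^2}\begin{pmatrix}-V/4&\Delta/2\\-\Delta/2&V/4\end{pmatrix}+O(\beta^2).
\]
Since $|\Delta|\leqslant V/4$, for small $c_0$ we get
\[
\tr M=2-\det(M-I)\geqslant2+\frac{3\pi^2}{64}\beta^2-C\beta^3\geqslant2+\frac{\beta^2}4.
\]
So the spectral radius of $M$ is at least $1+\beta/2\geqslant e^{\beta/4}$. The transfer matrix over one period is similar to $-M$. Over the whole block its spectral radius is therefore at least $e^D$, and (\ref{m4}) follows.

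Let $U_0$ and $U_1=TU_0$ be the values of $(u,u')$ at the ends of the chosen subinterval. Real rotations of $(u,u')$ preserve the flux. By the singular value decomposition we may thus assume that $U_0=(\xi_1,\xi_2)$ and $U_1=(\|T\|\xi_1,\|T\|^{-1}\xi_2)$. Hence
\[
|\IM\overline uu'|\leqslant|\xi_1||\xi_2|\leqslant\|T\|^{-1}|U_0||U_1|.
\]
Equation (\ref{m2}) and the Sobolev embedding on a unit interval give $|U_i|\leqslant C(1+|\mu|)\|u\|_{L_2(0,L)}$. Together with (\ref{m4}) this proves (\ref{m3}).

\subsection{Frame of mirrors}\label{ss:fr}

We fix $\alpha\in(0,\frac12)$ and numbers $\vartheta>\alpha$, $\gamma>0$ with $2\vartheta+\gamma<1$. Let $L_l$ be the length of the mirror with $h=2^{-\vartheta l}$ and $D=2^{\gamma l}$. By (\ref{m1}), the numbers $t_l:=\sum_{j\geqslant l}2^{-j}L_j$ are finite and tend to zero. We put
\[
q_l(s):=q_{2^{-\vartheta l},\,2^{\gamma l}}\big(2^l(s-t_{l+1})\big).
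\]
This function vanishes outside $J_l:=[t_{l+1},t_l]$, and $\|q_l\|_{C^\alpha}\leqslant C2^{(\alpha-\vartheta)l}$.

For a large integer $l_0$, let $Q$ be the $1$-periodic extension of $\sum_{l\geqslant l_0}q_l$, and let
\[
m_*(x):=1+\sum_{i=1}^dQ(x_i),\qquad F_l:=\{x:\ x_i\in[0,t_l]+\Z\ \text{for some }i\}.
\]
Then
\begin{equation}\label{small}
\|m_*-1\|_{C^\alpha}\to0\quad\text{as}\quad l_0\to\infty.
\end{equation}
We always assume that $t_{l_0}<\frac12$ and $d\sup|Q|\leqslant\frac12$.

The main property of this example is the following. \emph{If a medium coincides with $(I,m_*)$ on $F_l$ for some $l\geqslant l_0$, then}
\begin{equation}\label{thin}
|I_n|\leqslant C\exp(-cn^{\gamma/d})\quad\text{for all}\quad n\geqslant C_12^{dl},
\end{equation}
\emph{where the positive constants $C$, $c$, $C_1$ depend only on $d$, $\kappa$, $\gamma$.} Nothing else is assumed about the medium outside $F_l$.

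By (\ref{weyl}) we can choose $C_1$ so that $\l:=\l_n(k)\geqslant4^l$ for these $n$. Let $4^j\leqslant\l<4^{j+1}$. Then $j\geqslant l$, and $2^j$ is comparable with $n^{1/d}$. In the slab $\{x_1\in J_j\}\subset F_l$ we have
\[
A=I,\qquad m=q_j(x_1)+m'(x'),\qquad x':=(x_2,\ldots,x_d),\qquad m'\leqslant2.
\]
Consider the operator $-\Delta_{x'}-\l m'$ on $(0,1)^{d-1}$ with the quasiperiodic conditions given by $(k_2,\ldots,k_d)$. Let $\varphi_s$ be its orthonormal eigenfunctions and $\beta_s\geqslant-2\l$ its eigenvalues. An eigenfunction $u$ with the eigenvalue $\l$ expands in the slab as $\sum_su_s(x_1)\varphi_s(x')$, and
\[
-u_s''-\l q_ju_s=-\beta_su_s\quad\text{on }J_j.
\]
In the variable $2^j(x_1-t_{j+1})$ this is (\ref{m2}) with $\tau=4^{-j}\l$ and $\mu=-4^{-j}\beta_s\leqslant8$. So (\ref{m3}) yields
\[
|\IM\overline{u_s}u_s'|\leqslant C4^j\exp(-2^{\gamma j})\|u_s\|^2_{L_2(J_j)}.
\]
We use (\ref{der}) with $\Theta'$ supported in $J_j+\Z$. The fluxes are constant on $J_j$ and $\int_{J_j}\Theta'\,dx_1=1$. Therefore
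\[
|\p_{k_1}\l_n|=2\Big|\sum_s\IM\overline{u_s}u_s'\Big|\leqslant C4^j\exp(-2^{\gamma j})\leqslant C\exp(-cn^{\gamma/d}).
\]
This holds at every $k$ and in every coordinate direction, which proves (\ref{thin}).

Multiplying $A$ or $m$ by a constant only rescales the spectrum. So (\ref{thin}) also holds, with other constants, for media equal to $(c'I,c''m_*)$ on $F_l$, where $c',c''>0$ are fixed.

\subsection{Frame in divergence form}\label{ss:div}

The map $\psi\mapsto\det(I+\nabla^2\psi)-1$ is smooth from periodic $C^{2,\alpha}$ functions of zero mean to periodic $C^\alpha$ functions of zero mean. Its derivative at zero is the Laplacian, which is invertible by the Schauder estimates. We apply the inverse function theorem and (\ref{small}). For large $l_0$ we obtain a diffeomorphism $\phi(x)=x+\nabla\psi(x)$ that commutes with integer shifts and satisfies
\[
\det D\phi=m_*\Big/\int_\square m_*\,dx.
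\]
We put $A_*:=\big(D\phi\,D\phi^T/\det D\phi\big)\circ\phi^{-1}$. Then
\begin{equation}\label{small2}
\|\phi-\mathrm{id}\|_{C^{1,\alpha}}+\|A_*-I\|_{C^\alpha}\to0\quad\text{as}\quad l_0\to\infty.
\end{equation}
The substitution $u\mapsto u\circ\phi$ preserves $\fV_k$. It shows that a medium $(A,1)$ has the same band functions as
\[
\big(\det D\phi\,(D\phi)^{-1}(A\circ\phi)(D\phi)^{-T},\ \det D\phi\big).
\]
If $A=a_0A_*$ on $\phi(F_l)$ with a constant $a_0>0$, the latter medium has the form $(a_0I,c''m_*)$ on $F_l$. Hence \emph{estimate (\ref{thin}) holds for every medium $(A,1)$ such that $A=a_0A_*$ on $\phi(F_l)$}.

\subsection{Dielectric scaffold}\label{ss:sc}

Let $d=3$. We denote by $S$ the union of the lines through the points of $\Z^3$ parallel to the axes, and by $S_r$ its open $r$-neighbourhood, $r<\frac1{16}$. Let $\e_*=b$ on $S_r$ and $\e_*=a$ elsewhere. We show that \emph{there are absolute constants $r$ and $b_0$ such that $\cM(\e_*)$ has a gap whenever $b/a\geqslant b_0$}. By scaling we assume that $a=1$. In this subsection $C$ and $c$ are absolute constants, while $C_r$ depends only on $r$.

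We choose the representative of $k$ with $0<|k_j|\leqslant\pi$ and put $\zeta_j:=e^{\iu k_j}-1$. The positive eigenvalues of the fibres of $\curl\e_*^{-1}\curl$ and $\e_*^{-1}\curl\curl$ coincide. So the numbers $\l_n(k)$ are the min--max values of
\[
\frac{\|\curl E\|^2}{\mathcal N(E)},\qquad\mathcal N(E):=\min_{\psi\in\fV_k}\int_\square\e_*|E-\nabla\psi|^2\,dx,
\]
on $k$-quasiperiodic fields modulo gradients.

Let $\varrho_r$ be a standard even non-negative mollifier supported in the ball of radius $r$. We let $E_r:=\varrho_r*E$ and define $w(E)\in\mathbb{C}^3$ by
\[
w_j(E):=\int_0^1E_r(se_j)\cdot e_j\,ds.
\]
The Cauchy--Schwarz inequality and the definition give
\begin{equation}\label{w}
|w(E)|\leqslant Cr^{-1}\|E\|_{L_2(S_r\cap\square)},\qquad w(\nabla\psi)=(\varrho_r*\psi)(0)\,\zeta\quad\text{for }\psi\in\fV_k.
\end{equation}

We first estimate $\l_2$ from above. Fix $g\in C_0^\infty(\frac13,\frac23)$ with $\int g=1$. Let $f(s)$ equal $1$ for $s\leqslant r$, vanish for $s\geqslant\frac18$, and be linear in $\ln s$ in between. For $\xi\in\mathbb{C}^3$ orthogonal to $\zeta$, let $E$ be the quasiperiodic extension of
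\[
\sum_{j=1}^3\xi_j\,g(x_j)f\big(|x-x_je_j|\big)\,e_j.
\]
Then $\|\curl E\|^2\leqslant C|\xi|^2/|\ln r|$ and $w(E)=\xi$. By (\ref{w}), $|w(E-\nabla\psi)|\geqslant|\xi|$ for every $\psi\in\fV_k$, and so $\mathcal N(E)\geqslant cbr^2|\xi|^2$. The vectors $\xi$ form a two-dimensional space, whence
\begin{equation}\label{up}
\l_2(k)\leqslant\frac C{br^2|\ln r|}.
\end{equation}

We next estimate $\l_3$ from below. Each class modulo gradients contains a divergence-free field $E$. We normalize it by $\|\nabla E\|=\|\curl E\|=1$ and impose two linear conditions: $w(E)=z\zeta$ for some $z\in\mathbb{C}$. These conditions mean that the tangential component of $E_r$ has a continuous $k$-quasiperiodic primitive $\psi_0$ on $S$ with $\psi_0(0)=z$.

Let $\pi_r$ be the piecewise linear function with $\pi_r(s+1)=\pi_r(s)+1$ that vanishes on $[-2r,2r]$, equals $s$ on $[4r,1-4r]$, and is linear on the two intervals $\pm[2r,4r]$. The map $P(x):=(\pi_r(x_1),\pi_r(x_2),\pi_r(x_3))$ sends $S_{2r}$ into $S$, and it obeys $|P(x)-x|\leqslant Cr$, $|DP|\leqslant C$. On $S_{2r}$ we define
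\[
\psi(x):=\psi_0(P(x))+\int_0^1E_r\big(P(x)+s(x-P(x))\big)\cdot(x-P(x))\,ds.
\]
The homotopy formula for the $1$-form $E_r\cdot dx$ gives, for almost all $x\in S_{2r}$,
\[
|E_r(x)-\nabla\psi(x)|^2\leqslant Cr^2\sup_{|y-x|\leqslant Cr}|\curl E_r(y)|^2\leqslant Cr^{-1}\int_{|y-x|\leqslant Cr}|\curl E|^2\,dy.
\]
We integrate in $x$ and use $\|E-E_r\|\leqslant Cr\|\nabla E\|$. This yields
\begin{equation}\label{rod}
\|E-\nabla\psi\|_{L_2(S_{2r}\cap\square)}\leqslant Cr.
\end{equation}

It remains to extend $\psi$ with bounds uniform in $k$. We split off the lowest Fourier mode, $E=E_0e^{\iu k\cdot x}+E'$. Here $E_0\cdot k=0$ and $\|E'\|\leqslant C$. Let $\widehat\varrho:=\int\varrho_r(y)\cos(k\cdot y)\,dy\geqslant\frac12$. Then
\[
w_j(E_0e^{\iu k\cdot x})=\widehat\varrho\,E_{0,j}\frac{\zeta_j}{\iu k_j},\qquad\Big|\frac{\zeta_j}{k_j}\Big|\geqslant\frac2\pi.
\]
So the condition $w(E)=z\zeta$ and (\ref{w}) imply $|\widehat\varrho E_0-\iu zk|\leqslant C_r$. As $E_0$ is orthogonal to $k$, we get $|E_0|+|z||k|\leqslant C_r$. Consequently $\|E\|+\sup|E_r|\leqslant C_r$, and $|\psi-ze^{\iu k\cdot x}|\leqslant C_r$ on $S_{2r}$.

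Let $\chi$ be a periodic cut-off function that equals one on $S_r$ and is supported in $S_{2r}$. The function
\[
\widetilde\psi:=ze^{\iu k\cdot x}+\chi(\psi-ze^{\iu k\cdot x})
\]
belongs to $\fV_k$, equals $\psi$ on $S_r$, and obeys $\|\nabla\widetilde\psi\|\leqslant C_r$. By (\ref{rod}), $\mathcal N(E)\leqslant Cbr^2+C_r$. Hence
\begin{equation}\label{low}
\l_3(k)\geqslant(Cbr^2+C_r)^{-1}.
\end{equation}
We choose first $r$ small and then $b_0$ large. Then (\ref{up}) and (\ref{low}) give $\sup_k\l_2<\inf_k\l_3$ for $b\geqslant b_0$.

\section{Two-phase crystals}\label{s4}

\subsection{Local mean values and stability of bands}\label{ss:st}

Let $V$ be a bounded function on $\square$ that vanishes outside a finite or countable family of disjoint cubes $K\subset\square$ with sides at most $\eta$. We write $\la\,\cdot\,\ra_K$ for the mean value over $K$. As in \cite{Bo}, we decompose
\[
\int_KVu\overline v\,dx=|K|\la V\ra_K\la u\ra_K\la\overline v\ra_K+\int_KV\la u\ra_K\overline{(v-\la v\ra_K)}\,dx+\int_KV(u-\la u\ra_K)\overline v\,dx.
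\]
Applying the Poincar\'e inequality to the last two terms and summing over $K$, we obtain
\begin{equation}\label{mean}
\|V\|_\fM\leqslant\sup_K|\la V\ra_K|+C\eta\|V\|_{L_\infty}.
\end{equation}

Let $\l_n$ and $\l_n'$ be the band functions of two media $(A,m)$ and $(A,m')$. On the span of the first $n$ eigenfunctions of the first medium, (\ref{weyl}) gives $\|u\|^2_{W_2^1(\square)}\leqslant Cn^{2/d}\int_\square m|u|^2\,dx$. Therefore, on this span,
\[
\int_\square m'|u|^2\,dx\geqslant\big(1-Cn^{2/d}\|m-m'\|_\fM\big)\int_\square m|u|^2\,dx.
\]
The min--max principle and the symmetry between $m$ and $m'$ yield
\begin{equation}\label{stab}
|\l_n(k)-\l_n'(k)|\leqslant Cn^{4/d}\|m-m'\|_\fM,\qquad C=C(d,\kappa).
\end{equation}
If the bracket above is less than $\frac12$, this estimate follows directly from (\ref{weyl}).

We also use the standard properties of $H$-convergence of matrix coefficients \cite[Sect.~1.2]{Al}. It is compact and local, it follows from convergence almost everywhere, and it does not depend on the boundary conditions. We claim that \emph{each band function converges uniformly in $k$} in the following two situations, where $\kappa$ is fixed:
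\begin{enumerate}
\item[(i)] $A_j$ $H$-converges to $A$, and $m_j\to m$ weakly-$*$ in $L_\infty$;
\item[(ii)] $d=3$ and $\e_j\to\e$ almost everywhere.
\end{enumerate}
The band functions are uniformly Lipschitz, so we may fix $k$. In case (i), estimate (\ref{mean}) on finer and finer uniform grids shows that $\|m_j-m\|_\fM\to0$. By (\ref{stab}) we may then assume that $m_j=m$. In both cases the fibre resolvents, taken on divergence-free fields in case (ii), are uniformly bounded from $L_2(\square)$ into $W_2^1(\square)$. Applied to a fixed function, they converge weakly in $W_2^1(\square)$ to the limiting resolvent. In case (i) this is $H$-convergence, and in case (ii) one passes to the limit in the integral identity. The embedding into $L_2(\square)$ is compact and the resolvents are self-adjoint. So they converge in norm, and the claim follows.

For each of our operators, let $\cO_R$ be the set of two-phase functions for which some $\l>R$ lies outside the spectrum. By (\ref{weyl}), a bounded interval meets only a bounded number of bands. The claim then shows that \emph{$\cO_R$ is open in the $L_1(\square)$ distance}. The spectrum is unbounded and contains zero. Hence it has infinitely many gaps if and only if the function lies in $\cO_R$ for all $R\in\mathbb{N}$.

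\subsection{Proof of Theorem~\ref{t1}}

Let $\omega_d$ be the volume of the ball inscribed in $\square$, and let $m_0:=a+(b-a)\omega_d/2$. We fix $t\leqslant\d$ of the form $2^{-s}$, $s\in\mathbb{N}$, and put
\[
F:=\{x:\ x_i\in[0,t]+\Z\ \text{for some }i\}.
\]
We take the frame of Subsection~\ref{ss:fr}, with any admissible parameters and with $l_0$ so large that
\[
t_{l_0}\leqslant t,\qquad a<m_0m_*<a+(b-a)\omega_d.
\]

Consider a dyadic Whitney decomposition of $\square$. Each of its closed cubes meets only finitely many of the sets $F_l$. After subdividing each cube into finitely many dyadic ones, we obtain a partition of $F\cap\square$ into cubes $K$. It is locally finite in $\square$, and every cube meeting $F_l$, $l\geqslant l_0$, has side at most $\exp(-4^l)$.

In each cube $K$ we put $m=b$ on a concentric closed ball and $m=a$ on the rest of $K$. The radius is chosen so that
\[
\la m\ra_K=\la m_0m_*\ra_K.
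\]
By the choice of $l_0$, this ball lies in the interior of $K$. We extend $m$ periodically and let $m=m^0$ outside $F$. The function $m$ has the geometric properties stated in the theorem.

For $l\geqslant l_0$, let $m^l$ be the periodic function that equals $m_0m_*$ on the cubes meeting $F_l$ and equals $m$ elsewhere. Then $m^l=m_0m_*$ on $F_l$, so (\ref{thin}) holds for the medium $(I,m^l)$, with constants independent of $l$. The difference $m-m^l$ has zero mean value on each cube meeting $F_l$ and vanishes elsewhere. By (\ref{mean}),
\[
\|m-m^l\|_\fM\leqslant C\exp(-4^l).
\]
Given a large $n$, we choose $l$ such that $C_12^{dl}\leqslant n<C_12^{d(l+1)}$. Estimates (\ref{thin}) and (\ref{stab}) show that the $n$th band of $\Op(I,m)$ satisfies
\[
|I_n|\leqslant C\exp(-cn^{\gamma/d})+Cn^{4/d}\exp(-cn^{2/d}).
\]
Thus the spectrum is thin. \qed

\subsection{Proof of Theorem~\ref{t2}}

Let $\sigma_1:=1/b$ and $\sigma_2:=1/a$. For $\theta\in(0,1)$, let $s_-<s_+$ be the harmonic and arithmetic means of $\sigma_1$, $\sigma_2$ with the weights $\theta$, $1-\theta$. We denote by $G_\theta$ the set of symmetric $2\times2$ matrices whose eigenvalues $s_1,s_2$ lie in $[s_-,s_+]$ and satisfy
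\[
\sum_{i=1}^2\frac1{s_i-\sigma_1}\leqslant\frac1{s_--\sigma_1}+\frac1{s_+-\sigma_1},\qquad
\sum_{i=1}^2\frac1{\sigma_2-s_i}\leqslant\frac1{\sigma_2-s_-}+\frac1{\sigma_2-s_+}.
\]
The $G$-closure theorem \cite{Ta}, \cite{LC}, \cite[Sects.~2.1, 2.2]{Al} states the following. Let $\theta(x)$ and $A(x)$ be measurable on $\square$, with $A(x)\in G_{\theta(x)}$ almost everywhere. Then there are two-phase functions $\e_j$ such that $\e_j\to a+(b-a)\theta$ weakly-$*$ and $\e_j^{-1}I$ $H$-converges to $A$.

Let $a_0:=(s_-+s_+)/2$, computed for $\theta=\frac12$. By strict convexity, all inequalities defining $G_{1/2}$ are strict for the matrix $a_0I$. Hence $A\in G_\theta$ for all pairs $(\theta,A)$ close to $(\frac12,a_0I)$. By (\ref{small}) and (\ref{small2}), for large $l_0$ the $G$-closure theorem applies to
\[
a+(b-a)\theta=m_0m_*,\qquad A=a_0A_*,\qquad m_0:=(a+b)/2.
\]
We fix the corresponding sequence $\e_j$.

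The closed periodic sets $\Omega_l:=F_l\cup\phi(F_l)$ decrease to a null set and have null boundaries. For large $l_0$ we have $\Omega_{l_0}\subset\Pi(\d)$. We define pairs $(m^l,A^l)$, $l\geqslant l_0$, by induction, so that
\[
(m^l,A^l)=(m_0m_*,a_0A_*)\quad\text{on }\Omega_l,\qquad m^l\in\{a,b\},\quad A^l=(m^l)^{-1}I\quad\text{outside }\Omega_l.
\]
For $l=l_0$ we take $m^l=\e^0$ outside $\Omega_l$. The pair $(m^{l+1},A^{l+1})$ is obtained from $(m^l,A^l)$ by replacing it with $(\e_j,\e_j^{-1}I)$ on $\Omega_l\setminus\Omega_{l+1}$, where $j$ is to be chosen.

As $j\to\infty$, we have $m^{l+1}\to m^l$ weakly-$*$. By locality, $A^{l+1}$ $H$-converges to $A^l$. So, by (i), we can choose $j$ such that the band functions of both $\Op(I,m^l)$ and $\Op(A^l,1)$ change by at most $\exp(-4^l)$, for all $k$ and all $n\leqslant C_14^{l+1}$. Here $C_1$ is a constant in (\ref{thin}) that serves both operators.

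Almost everywhere the pairs $(m^l,A^l)$ are eventually constant. Their limit is $(\e,\e^{-1}I)$ with a two-phase function $\e$, and $\e=\e^0$ outside $\Pi(\d)$. By (i), the band functions converge to those of the two summands of $\cM(\e)$.

Given a large $n$, let $C_14^l\leqslant n<C_14^{l+1}$. Estimate (\ref{thin}) holds for $\Op(I,m^l)$ by Subsection~\ref{ss:fr} and for $\Op(A^l,1)$ by Subsection~\ref{ss:div}. All later steps together move the $n$th band functions by at most $2\exp(-4^l)\leqslant2e^{-cn}$. Hence both summands of $\cM(\e)$ have thin spectra. \qed

\subsection{Proof of Theorem~\ref{t3}}

We first show that, for each $R$ and $\d\in(0,\frac12)$, every two-phase function can be changed inside $\Pi(\d)$ so as to belong to $\cO_R$.

By Subsection~\ref{ss:sc}, there is a compact interval $\Lambda\subset(0,\infty)$ of positive length that is disjoint from the spectrum of $\cM(\e_*)$. For a large integer $N$, we replace the given function on $\Pi(\d)$ by $\e_*(Nx)$ and denote the result by $\e$.

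Let $\l=\l_n(k)\in N^2\Lambda$ be an eigenvalue of a fibre of $\cM(\e)$, with an eigenfield $H$, $\|H\|=1$. For a periodic set $\Omega$ we put
\[
[G]_\Omega^2:=\int_{\Omega\cap\square}\big(|\curl G|^2+N^2|G|^2\big)\,dx,
\]
and we omit the subscript when $\Omega=\R^3$. Then $[H]\leqslant CN$. Consider the form
\[
\mathfrak g(G,G'):=\int_\square\big(\e_*^{-1}(Nx)\curl G\cdot\curl\overline{G'}-\l G\cdot\overline{G'}\big)\,dx
\]
on $k$-quasiperiodic fields. Every point $s$ of the spectrum of $\cM(\e_*(N\,\cdot))$, including $s=0$, satisfies $|s-\l|\geqslant c(s+N^2)$. By the spectral theorem,
\begin{equation}\label{infsup}
[G]\leqslant C\sup_{[G']=1}|\mathfrak g(G,G')|,
\end{equation}
with $C$ independent of $N$, $k$, $\l$.

Let $\Omega(t):=\{x:\ \dist(x_1,\Z)\leqslant t\}$, $t\leqslant\d$. We take a periodic cut-off function $\chi(x_1)$ that equals one on $\Omega(t/2)$ and is supported in $\Omega(t)$. There $\e=\e_*(Nx)$, so $\mathfrak g(H,\chi G')=0$. Consequently
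\[
|\mathfrak g(\chi H,G')|=|\mathfrak g(\chi H,G')-\mathfrak g(H,\chi G')|
\leqslant C\int_\square|\chi'|\big(|H||\curl G'|+|\curl H||G'|\big)\,dx.
\]
By (\ref{infsup}) this gives $[H]_{\Omega(t/2)}\leqslant C(tN)^{-1}[H]_{\Omega(t)}$. Applying it twice, we get $[H]_{\Omega(\d/4)}\leqslant C_\d N^{-1}$. Now (\ref{der}), with $\Theta'$ supported in $\Omega(\d/4)$, yields
\[
|\p_{k_1}\l_n|\leqslant C_\d N^{-1}[H]^2_{\Omega(\d/4)}\leqslant C_\d N^{-3}.
\]
The same is true in the other two directions, at every $k$ with $\l_n(k)\in N^2\Lambda$.

Thus each band meets $N^2\Lambda$ in an interval of length at most $C_\d N^{-3}$. By (\ref{weyl}), at most $CN^3$ bands meet $N^2\Lambda$. Their union has measure at most $C_\d$ there, while $|N^2\Lambda|\to\infty$. So $\e\in\cO_R$ for large $N$.

We now iterate, starting from $\e^0$ and $\d_1\leqslant\d$. At step $j$ we change $\e^{j-1}$ inside $\Pi(\d_j)$ and obtain $\e^j\in\cO_j$. Since $\cO_j$ is open, we can choose $\d_{j+1}<\d_j/2$ so small that every two-phase function equal to $\e^j$ outside $\Pi(\d_{j+1})$ lies in $\cO_j$. The functions $\e^j$ converge almost everywhere, and their limit lies in all the sets $\cO_j$. \qed

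\subsection{Proof of Theorem~\ref{t4}}

By Subsection~\ref{ss:st}, the set in question is the intersection of the open sets $\cO_R$, $R\in\mathbb{N}$. It is dense by Theorems~\ref{t1}--\ref{t3}, because the measure of $\Pi(\d)\cap\square$ tends to zero with $\d$. \qed

\section{H\"older coefficients}\label{s5}

\subsection{Proof of Theorem~\ref{t5}}

We take $m=m_*$ and $A=A_*$ with a large $l_0$. The bound on the norms follows from (\ref{small}) and (\ref{small2}). Both spectra are thin by (\ref{thin}) with $l=l_0$ and by Subsection~\ref{ss:div}. \qed

\subsection{Proof of Theorem~\ref{t6}}

We may assume that $\frac12<\alpha<1$. After adding to the functions $m_i$ constants with zero sum, we have $m_i\geqslant3s_0$ for some $s_0>0$. Let $\omega$ be large. We call $s\in[-s_0,s_0]$ \emph{good} for the index $i$ if the equation
\begin{equation}\label{hill}
-u''=\omega^2(m_i+s)u
\end{equation}
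has a non-trivial quasiperiodic solution with a real quasimomentum.

We shall prove that the measure of the set of values that are not good tends to zero as $\omega\to\infty$. By Fubini's theorem, for every large $\omega$ there are then good values $s_1,\ldots,s_d$ with zero sum. The product of the corresponding solutions is a quasiperiodic solution of $-\Delta u=\omega^2mu$. So $\omega^2$ lies in the spectrum, as required.

We fix $i$. Let $\widetilde m$ be the mollification of $m_i$ at the scale $1/\omega$, and put
\[
r:=m_i-\widetilde m,\qquad p:=(\widetilde m+s)^{1/2},\qquad
\Phi(x,s):=\int_0^x\Big(p+\frac r{2p}\Big)\,dy,\qquad g:=\frac{p'+\iu\omega r}{2p},
\]
where $|s|\leqslant2s_0$ and the prime denotes $\p_x$. We have $|r|\leqslant C\omega^{-\alpha}$ and $|\widetilde m'|\leqslant C\omega^{1-\alpha}$. Hence $|\p_s^jg|\leqslant C\omega^{1-\alpha}$ for $j\leqslant2$.

For a solution of (\ref{hill}), the functions
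\[
w_\pm:=e^{\mp\iu\omega\Phi}\big(p^{1/2}u\pm(\iu\omega)^{-1}p^{-1/2}u'\big)
\]
satisfy
\[
w_+'=fw_-,\qquad w_-'=\overline fw_+,\qquad f:=ge^{-2\iu\omega\Phi}.
\]
Let $X(x)$ be the fundamental matrix of this system with $X(0)=I$. As $p$ is periodic, the trace of the monodromy matrix of (\ref{hill}) equals
\begin{equation}\label{trace}
2\cos\omega\Phi(1,s)+O\big(\|X(1)-I\|\big).
\end{equation}
The value $s$ is good if this trace lies in $[-2,2]$.

For large $\omega$ and $x,y\in[0,1]$, the first $s$-derivative of $\Phi(x,s)-\Phi(y,s)$ is at least $c|x-y|$ in modulus. The next two derivatives are $O(|x-y|)$. Let $\chi\in C_0^\infty(-2s_0,2s_0)$ be non-negative and equal to one on $[-s_0,s_0]$. Two integrations by parts give
\[
\Big|\int\chi(s)f(x,s)\overline{f(y,s)}\,ds\Big|\leqslant C\omega^{2-2\alpha}(1+\omega|x-y|)^{-2}.
\]
So for each interval $J\subset[0,1]$,
\begin{equation}\label{tt}
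\int_{-s_0}^{s_0}\Big|\int_Jf\,dx\Big|^2ds\leqsl\,C\omega^{2-2\alpha}|J|\min\{|J|,\omega^{-1}\}.
\end{equation}

We fix $\nu\in(1/\alpha,2)$ and put
\[
v(s):=\sum_{j\geqslant0}\bigg(\sum_{|J|=2^{-j}}\Big|\int_Jf\,dx\Big|^\nu\bigg)^{1/\nu},
\]
where $J$ runs over the dyadic subintervals of $[0,1]$. By (\ref{tt}) and the H\"older inequality,
\[
\int_{-s_0}^{s_0}v\,ds\leqslant C\omega^{1-\alpha}\sum_{j\geqslant0}2^{j(\frac1\nu-\frac12)}\min\{2^{-j},\omega^{-1}\}^{1/2}\leqslant C\omega^{\frac1\nu-\alpha}\to0.
\]

Let $\|\cdot\|_{\nu,J}$ denote the $\nu$-variation on $J$, and let $\|\cdot\|_\nu$ be that on $[0,1]$. We write our system as $X'=Y'X$ with $Y(0)=0$. Up to a null set, each interval is a disjoint union of dyadic ones, at most two of each length. The Minkowski inequality therefore gives $\|Y\|_\nu\leqslant Cv(s)$. Since $\nu<2$, Young's inequality \cite{Yo} states that for $J=[x,y]$
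\[
\Big\|\int_JY'(t)\big(X(t)-X(x)\big)\,dt\Big\|\leqslant C\|Y\|_{\nu,J}\|X\|_{\nu,J}.
\]
It implies $\|X\|_\nu\leqslant C(1+\|X\|_\nu)\|Y\|_\nu$. The number $\|X\|_\nu$ is finite because $X$ is Lipschitz. Hence $\|X(1)-I\|\leqslant Cv(s)$ whenever $v(s)$ is small enough.

Let $\eta>0$ be small. By (\ref{trace}), a value $s$ is good unless
\[
v(s)>\eta\qquad\text{or}\qquad|\cos\omega\Phi(1,s)|>1-C\eta.
\]
The measure of the first set tends to zero as $\omega\to\infty$. Since $c\leqslant\p_s\Phi(1,s)\leqslant C$, the measure of the second set is at most $C(\eta^{1/2}+\omega^{-1})$. Letting $\omega\to\infty$ and then $\eta\to0$, we obtain the required statement.

For $d=2$, the spectrum of $\cM(m)$ contains that of $\Op(I,m)$, and by (\ref{weyl}) a bounded interval contains only finitely many gaps. \qed

\end{document}
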